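# The sharp jumbledness exponent for triangle and cycle removal in pseudorandom graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kohayakawa, Rödl, Schacht and Skokan proved the triangle removal lemma for subgraphs of $(p,\beta)$-jumbled graphs with $\beta=o(p^3n)$, and conjectured that $\beta=o(p^2n)$ suffices. We disprove this conjecture: both removal and stability fail at $\beta=O(p^3n)$. More generally, the sharp exponent for an odd cycle $C_\ell$ is $1+2/(2\ell-5)$. For $\ell\ge5$ this improves the known bounds on both sides. We also find the sharp exponent for partite removal of even cycles, lower the Conlon–Fox–Zhao exponent for $K_r$ from $r$ to $r-1/2$ for all $r\ge4$, and show that the exponent 3 in Roth's theorem relative to Fourier-uniform sets is optimal.

## 1. Introduction

A graph is *$(p,\beta)$-jumbled* if $|e(X,Y)-p|X||Y||\le\beta\sqrt{|X||Y|}$ for all vertex sets $X,Y$. For a bipartite graph, $X$ and $Y$ range over subsets of the two sides. An *$(n,d,\lambda)$-graph* is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$. By the expander mixing lemma it is $(d/n,\lambda)$-jumbled.

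We say that one of the following properties *holds at exponent $\kappa$* if for every $\varepsilon>0$ there are $c,\delta>0$ that make it true for all $n$ and all $0<p\le1$.

* **$H$-removal.** Let $G$ be a subgraph of an $n$-vertex $(p,cp^\kappa n)$-jumbled graph. If $G$ has at most $\delta p^{e(H)}n^{v(H)}$ copies of $H$, then it can be made $H$-free by deleting at most $\varepsilon pn^2$ edges.
* **$H$-stability**, for $H$ of chromatic number $k+1\ge3$. Let $G$ be a subgraph of such a graph. If $G$ is $H$-free and $e(G)\ge(1-1/k-\delta)pn^2/2$, then it can be made $k$-partite by deleting at most $\varepsilon pn^2$ edges.
* **Partite $C_\ell$-removal.** Let $V_i$, $i\in\mathbb Z_\ell$, be disjoint $n$-sets, with a $(p,cp^\kappa n)$-jumbled bipartite graph between each $V_i$ and $V_{i+1}$. Let $G$ be a subgraph of their union. If $G$ has at most $\delta p^\ell n^\ell$ *transversal* cycles (with one vertex in each $V_i$), then they can all be destroyed by deleting at most $\varepsilon pn^2$ edges.

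### Previous results

Kohayakawa, Rödl, Schacht and Skokan [KRSS] proved triangle removal at exponent 3 and conjectured it at exponent 2. Conlon, Fox and Zhao [CFZ] conjectured the contrary, while Allen, Böttcher, Skokan and Stein [ABSS] favoured the original conjecture. The question is Problem 3.3 in Conlon's survey [C] of August 2026, which also lists the stability version as open.

Conlon, Fox and Zhao proved removal and stability for $K_r$ at exponent $r$. For cycles their exponents are 3 for $C_3$, 2 for $C_4$, $1+1/(\ell-3)$ for odd $\ell\ge5$, and $1+1/(\ell-4)$ for even $\ell\ge6$. The odd-cycle removal lemmas of [CFSZ, Pa] assume a bounded normalized count of $C_{\ell-1}$. The eigenvalue bound guarantees this at the same exponent $1+1/(\ell-3)$.

For odd $\ell$, the known obstructions are the $C_\ell$-free graphs of Alon [A] and Alon–Kahale [AK], at exponent $1+1/(\ell-2)$. That is the correct exponent for the Turán property [SSV, BLS].

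### New results

For $\ell\ge3$ put
$$
\kappa_\ell=\begin{cases}1+\dfrac{2}{2\ell-5},&\ell\text{ odd},\\[2mm] 1+\dfrac1{\ell-3},&\ell\text{ even}.\end{cases}
$$
Thus $\kappa_3,\dots,\kappa_7$ are $3,\ 2,\ 7/5,\ 4/3,\ 11/9$.

**Theorem 1.1.** *Fix an odd $\ell\ge3$. For each of (a) and (b) there is an infinite sequence of $(n,d,\lambda)$-graphs $\Gamma$, of density $p=d/n$, with*
$$d=\Theta(n^{4/(2\ell-1)}),\qquad \lambda=O(\sqrt d)=O(p^{\kappa_\ell}n),$$
*and subgraphs $G\subseteq\Gamma$ with $e(G)=e(\Gamma)/2$ that have the stated property.*

*(a) $G$ has $o(p^\ell n^\ell)$ copies of $C_\ell$, but at least $e(G)/\ell$ edges must be deleted to make it $C_\ell$-free.*

*(b) $G$ is $C_\ell$-free, but every bipartite subgraph of $G$ has at most $(1/2+o(1))e(G)$ edges.*

The case $\ell=3$ disproves the conjecture of [KRSS] and answers both of these questions from [C]. The construction is optimal for every $\ell$.

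**Theorem 1.2.** *For every $\ell\ge3$, partite $C_\ell$-removal holds at exponent $\kappa$ if and only if $\kappa\ge\kappa_\ell$. For odd $\ell$, the same is true of $C_\ell$-removal and of $C_\ell$-stability.*

Sufficiency was previously known for $\ell=3,4$. Next we show that the triangle is the only clique $K_r$, $r\ge3$, for which the exponent $r$ is sharp.

**Theorem 1.3.** *For every $r\ge4$, $K_r$-removal and $K_r$-stability hold at exponent $r-1/2$.*

It is also shown in [KRSS] that Roth's theorem holds relative to a set of density $p$ whose nontrivial Fourier coefficients are $o(p^3n)$. This exponent is optimal too.

**Theorem 1.4.** *For every large $n$ there are sets $A\subseteq B\subseteq\mathbb Z_n$, with $p=|B|/n=n^{-1/5-o(1)}$ and $|A|\ge|B|/300$, such that $A$ contains no nontrivial three-term progression and*
$$\max_{k\ne0}\Big|\sum_{x\in B}e^{2\pi ikx/n}\Big|\le n^{2/5+o(1)}=p^{3-o(1)}n.$$

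### Method and credits

The positive results parallel the key idea of Borgs, Chayes, Cohn and Zhao [BCCZ, Proposition 2.17 and Theorem 2.20]. They model a sparse graph in cut norm by a kernel that is bounded only in an integral norm, and they count in such kernels by truncation and Hölder's inequality.

We use an $L^2$ model because its cut-norm error is polynomially small (Lemma 4.1). We then truncate the singular values of the graph, where [BCCZ] truncates the values of the kernel. Our counterexamples are spectral analogues of their endpoint example [BCCZ, Proposition 2.22]: a perturbation that vanishes in cut norm but not in the critical norm.

Other ingredients have the following sources.

* The duality proof of dense model theorems is due to [Go, RTTV]. Models bounded in $L^2$ appear in additive number theory in [HR].
* Grothendieck's inequality was used to pass from discrepancy to eigenvalues in [ACHKRS].
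* Pascadi [Pa] used Schatten norms to count cycles in sparse graphs.
* Our hosts are Cayley graphs of sumsets, as in [A, AK]. The trace condition in Section 2.1 follows Kopparty [Ko].

The new ingredient in the constructions is a quadratic-character constraint on cycles (Lemma 2.1). Implied constants may depend on $\ell$ or $r$.

## 2. The constructions

Let $q\equiv1\pmod4$ be a power of a prime $\rho$. Let $\chi$ be the quadratic character of $\mathbb F_q$, so that $\chi(-1)=1$. Let $\psi(x)=e^{2\pi i\operatorname{Tr}(x)/\rho}$, where $\operatorname{Tr}$ is the trace to $\mathbb F_\rho$. Define
$$\gamma(t)=(1,t,\dots,t^{N-1})\in\mathbb F_q^N.$$
Any $N$ distinct vectors $\gamma(t)$ are linearly independent.

Identify $f\in\mathbb F_q^N$ with the polynomial $f(t)=f\cdot\gamma(t)$. The Cayley graph of a symmetric set $S\subseteq\mathbb F_q^N$ has eigenvalues $\widehat S(f)=\sum_{x\in S}\psi(f\cdot x)$.

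**Lemma 2.1.** *Let $N$ be odd. Suppose that $\sum_{j=0}^Nc_j\gamma(t_j)=0$ and $\chi(c_0c_1\cdots c_N)=-1$. Then*
$$\sum_{j:\,t_j=t}c_j=0\quad\text{for every }t\in\mathbb F_q.\tag{1}$$
*Only $O_N(q^{N+1})$ tuples $(c_j,t_j)_{j=0}^N$ satisfy (1).*

*Proof.* If the $t_j$ are not all distinct, (1) follows from linear independence.

Suppose they are distinct, and let $P(x)=\prod_j(x-t_j)$. The linear relations among the $\gamma(t_j)$ form a one-dimensional space. For $0\le i<N$, the coefficient of $x^N$ in the Lagrange interpolation formula for $x^i$ gives $\sum_jt_j^i/P'(t_j)=0$. Hence $c_j=c/P'(t_j)$ for some $c$, and
$$\prod_jc_j=\pm\frac{c^{N+1}}{\prod_{i<j}(t_i-t_j)^2}.$$
This is a square, a contradiction.

For the count, fix the pattern of equalities among the $t_j$, with $k$ classes say. There are at most $q^k$ choices of the points and at most $q^{N+1-k}$ choices of the coefficients. ∎

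For $T\subseteq\mathbb F_q$ and $f\ne0$ we have
$$\Big|\sum_{t\in T}\sum_{a\ne0}\psi(af(t))\Big|\le Nq,\qquad \Big|\sum_{t\in T}\sum_{a\ne0}\chi(a)\psi(af(t))\Big|\le q^{3/2}.\tag{2}$$
Indeed, the first sum equals $q\,|\{t\in T:f(t)=0\}|-|T|$. In the second, each inner sum is zero or a Gauss sum of modulus $\sqrt q$.

For the rest of this section, fix a prime $\rho\equiv1\pmod 4$ with $\rho>\max(\ell,5)$. Let $q\to\infty$ through the powers of $\rho$.

### 2.1. Odd cycles: proof of Theorem 1.1

Let $N=2\ell-1$ and $n=q^N$. Split $\mathbb F_q^*$ into sets $T_0,T_1$ of equal size. Given sets $A_t\subseteq\mathbb F_q^*$, put
$$S=\{a\gamma(s)+b\gamma(t):\ s\in T_0,\ t\in T_1,\ a\in A_s,\ b\in A_t\}.$$
Since $N\ge4$, these representations are unique and $0\notin S$. Let $S^-\subseteq S$ consist of the elements with $\chi(ab)=-1$.

For $i=0,1$ write
$$\Sigma_i(f)=\sum_{t\in T_i}\sum_{a\in A_t}\psi(af(t)),\qquad \Sigma_i^\chi(f)=\sum_{t\in T_i}\sum_{a\in A_t}\chi(a)\psi(af(t)).$$
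Then
$$\widehat S=\Sigma_0\Sigma_1,\qquad \widehat{S^-}=\tfrac12\big(\Sigma_0\Sigma_1-\Sigma_0^\chi\Sigma_1^\chi\big).\tag{3}$$

In both parts of the theorem we take $A_t=\mathbb F_q^*$ for $t\in T_1$, and symmetric sets $A_s$ of size $\Theta(q)$ for $s\in T_0$. Then $S$ and $S^-$ are symmetric, and $|S^-|=|S|/2$. Let $\Gamma$ and $G$ be their respective Cayley graphs. We have
$$d=\Theta(q^4),\qquad p=\Theta(q^{-(2\ell-5)}),\qquad p^{\kappa_\ell}n=\Theta(q^2).$$
By (2) and (3), the required bound $\lambda=O(q^2)$ holds provided that $\Sigma_0(f)=O(q)$ for all $f\ne0$.

Suppose that $\ell$ elements of $S^-$ sum to zero. The product of their $2\ell$ coefficients has character $(-1)^\ell=-1$. So by Lemma 2.1, *every such relation satisfies (1).*

**Part (a).** Take $A_s=\mathbb F_q^*$ for all $s\in T_0$. Then (2) bounds $\Sigma_0$. By Lemma 2.1, the number of closed walks of length $\ell$ in $G$ is
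$$O(nq^{2\ell})=O(p^\ell n^\ell/q).$$

The set $S^-$ is closed under multiplication by nonzero scalars, and $\rho>\ell$. Hence, for each $x\in\mathbb F_q^N$ and $y\in S^-$,
$$(x,\ x+y,\ \dots,\ x+(\ell-1)y)\tag{4}$$
is an $\ell$-cycle in $G$. There are $2e(G)$ such labelled cycles. Each ordered edge occurs exactly once in each of the $\ell$ positions. Deleting an edge therefore destroys at most $2\ell$ of them, which proves (a).

**Part (b).** For $s\in T_0$ take $A_s=\{a:\operatorname{Tr}(a/s)=\pm1\}$, a set of size $2q/\rho$. The sum
$$\sum_{a\in A_s}\psi(af(s))=\sum_{\operatorname{Tr}u=\pm1}\psi(u\,sf(s))$$
runs over two cosets of $\ker\operatorname{Tr}$, so it vanishes unless $sf(s)\in\mathbb F_\rho$. For $f\ne0$ the polynomial $xf(x)$ is nonconstant and has degree at most $N$. Thus at most $\rho N$ values of $s$ contribute, and $|\Sigma_0(f)|\le2Nq$.

Suppose that $\ell$ elements $a_i\gamma(s_i)+b_i\gamma(t_i)$ of $S^-$ sum to zero. Then (1) gives $\sum_ia_i/s_i=0$. Taking traces, a sum of $\ell$ signs vanishes modulo $\rho$. This is impossible because $\ell$ is odd and $\ell<\rho$. So $G$ is $C_\ell$-free.

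Finally, (2), (3) and the trivial bound $|\Sigma_0^\chi|\le q^2$ show that the nontrivial eigenvalues of $G$ are $O(q^{7/2})=o(d)$. By the expander mixing lemma, every cut of $G$ has at most $(1/2+o(1))e(G)$ edges. ∎

*Remark.* Replacing $\mathbb F_q^N$, $S$ and $S^-$ by their products with $\mathbb F_\rho^j$ multiplies $n,d,\lambda$ by $\rho^j$. It preserves $p$ and properties (a) and (b). So for triangles, the failure at $\beta=O(p^3n)$ occurs throughout the range $n^{-1/5}\le p=o(1)$, up to constant factors in $n$ and $p$.

### 2.2. Necessity in Theorem 1.2

Let $\kappa<\kappa_\ell$. Since $p\to0$, the graphs above have $\lambda=o(p^\kappa n)$. Thus $C_\ell$-removal and $C_\ell$-stability fail at exponent $\kappa$ for odd $\ell$.

For the partite statement, take $\ell$ copies of $\mathbb F_q^N$ and join $x\in V_i$ to $x+S\subseteq V_{i+1}$. For odd $\ell$ use the sets of part (a), and keep the edges with difference in $S^-$. There are $o(p^\ell n^\ell)$ transversal cycles, and (4) gives $pn^2/2$ edge-disjoint ones.

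For even $\ell$, let $N=\ell-1$, $n=q^N$ and
$$S=\{a\gamma(t):a\ne0,\ t\in\mathbb F_q\},\qquad S^\pm=\{a\gamma(t):\chi(a)=\pm1\}.$$
Now $p=\Theta(q^{-(\ell-3)})$, and (2) gives $\lambda\le Nq=O(p^{\kappa_\ell}n)$. Keep the differences in $S^-$ between $V_1$ and $V_2$, and those in $S^+$ for all other pairs. By Lemma 2.1 there are $O(nq^\ell)=O(p^\ell n^\ell/q)$ transversal cycles.

Choose a nonsquare $z_1$ and write $-z_1=u^2+v^2$. Necessarily $u,v\ne0$. Put
$$(z_2,\dots,z_\ell)=\big(u^2,\ (3v/5)^2,\ (4v/5)^2,\ 1,-1,\dots,1,-1\big).$$
These are nonzero squares, and $\sum_iz_i=0$. For $x\in V_1$ and $y\in S^+$, the steps $z_1y,\dots,z_\ell y$ starting from $x$ form a transversal cycle. Any edge of this cycle determines $y$ and $x$. So we again have $pn^2/2$ edge-disjoint transversal cycles. ∎

## 3. Proof of Theorem 1.4

By the prime number theorem in progressions, there is a prime $q\equiv1\pmod4$ with $n\le q^5\le2n$. By Behrend's construction [Be], there is a progression-free set $B_0\subseteq\mathbb F_q$ of size $q^{1-o(1)}$.

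Define $S^-\subseteq S\subseteq\mathbb F_q^5$ as at the start of Section 2.1, with
$$A_t=(u_tB_0+v_t)\setminus\{0\}\qquad(t\in T_0\cup T_1),$$
where all $u_t\in\mathbb F_q^*$ and $v_t\in\mathbb F_q$ are independent and uniform. Then $|S|=q^{4-o(1)}$.

**Fourier coefficients.** Fix $f\ne0$ and let $Z_t=\sum_{a\in u_tB_0+v_t}\psi(af(t))$. These variables are independent and bounded by $q$. If $f(t)\ne0$, then $\mathbb EZ_t=0$, and Parseval's identity gives
$$\mathbb E|Z_t|^2=\frac{|B_0|(q-|B_0|)}{q-1}\le q.$$
The at most four roots of $f$ and the deletion of $0$ contribute at most $5q$ to $\Sigma_i(f)$. By Bernstein's inequality, $|\Sigma_i(f)|=O(q\log q)$ with probability at least $1-q^{-6}$.

Similarly, $\Sigma_i^\chi(0)$ has mean zero and variance at most $q^3$, so $|\Sigma_i^\chi(0)|\le q^{7/4}$ with probability $1-o(1)$. By a union bound and (3), we can fix a choice for which
$$\max_{f\ne0}|\widehat S(f)|=O(q^2\log^2q),\qquad |S^-|=(1/2+o(1))|S|.$$

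**The set $S^-$ is progression-free.** Suppose that $x-2y+z=0$ with $x,y,z\in S^-$. The product of the six coefficients is a nonsquare, so (1) holds. No point can carry just one coefficient, since the coefficients are nonzero. Hence the three points of $T_0$ coincide, and so do the three points of $T_1$. Each $A_t$ is progression-free, so $x=y=z$.

**Transfer to $\mathbb Z_n$.** Let $\iota(x)=\sum_{j=0}^4x_jq^j$, with digits $0\le x_j<q$, and let $\sigma=|S|/q^5$.

For real $\theta$, each function $x_j\mapsto e^{2\pi i\theta q^jx_j}$ is a linear combination of characters of $\mathbb F_q$. Summing geometric series shows that the coefficients have absolute sum $O(\log q)$. The same bound holds for the indicator of an interval in $\mathbb Z_{q^5}$. Therefore, uniformly in $\theta$ and in intervals $I\subseteq[0,q^5)$,
$$\Big|\sum_{y\in I}\big(1_{\iota(S)}(y)-\sigma\big)e^{2\pi i\theta y}\Big|=O(q^2\log^8q).\tag{5}$$

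Two intervals of length $n$ cover $[0,q^5)$. Let $I$ be one that contains at least half of $\iota(S^-)$, and let $B$ be the image of $\iota(S)\cap I$ in $\mathbb Z_n$. Taking $\theta=k/n$ in (5) gives the claimed size (for $k=0$) and the claimed Fourier bound (for $k\ne0$).

Split $\iota(S^-)\cap I$ into 64 classes, according to which half of $I$ contains the number and which half of $[0,q)$ contains each digit. Let $A$ be the image of a largest class. Then $|A|\ge|S^-|/128\ge|B|/300$.

Within a class we have $|x-2y+z|<n$, and $|x_j-2y_j+z_j|<q$ for every digit. A progression modulo $n$ in $A$ is therefore a progression in $\mathbb Z$, and then a progression in every digit. It thus comes from a progression in $S^-$ and is trivial. ∎

## 4. An $L^2$ model and the singular values

A *kernel* is a real function $f$ on a product $X\times Y$ of finite probability spaces. It defines an operator from $L^2(Y)$ to $L^2(X)$ by $(f\phi)(x)=\mathbb E_yf(x,y)\phi(y)$. We write $s_j(f)$ for its singular values, $\|f\|_{\rm op}$ for its operator norm, and
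$$\|f\|_{S_a}=\Big(\sum_js_j(f)^a\Big)^{1/a}.$$
Thus $\|f\|_{S_2}=\|f\|_2=(\mathbb Ef^2)^{1/2}$. We use the cut norm in the form
$$\|f\|_\square=\max_{|\phi|,|\phi'|\le1}\big|\mathbb E f(x,y)\phi(x)\phi'(y)\big|.$$
It is at most $\|f\|_{\rm op}$, and at most four times the same maximum taken over indicator functions.

**Lemma 4.1 ($L^2$ model).** *Suppose that $0\le g\le\nu$ and $\|\nu-1\|_\square\le\eta\le1$. Then there is a kernel $w$ with $\|w\|_2\le2$ and $\|g-w\|_\square\le2\sqrt\eta$.*

*Proof.* Let $\mathcal C$ be the convex hull of the kernels $\phi(x)\phi'(y)$ with $|\phi|,|\phi'|\le1$. It is compact, symmetric about $0$, and closed under pointwise products. For $M\in\mathcal C$, Cauchy–Schwarz gives
$$\mathbb E[gM]\le(\mathbb E\nu)^{1/2}\big(\mathbb E[\nu M^2]\big)^{1/2}\le\sqrt2\,\big(\|M\|_2^2+\eta\big)^{1/2}\le2\|M\|_2+2\sqrt\eta.$$
By the minimax theorem,
$$\min_{\|w\|_2\le2}\ \max_{M\in\mathcal C}\mathbb E[(g-w)M]=\max_{M\in\mathcal C}\big(\mathbb E[gM]-2\|M\|_2\big)\le2\sqrt\eta.\qquad∎$$

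We use Grothendieck's theorem in its factorization form (see [Pi]). It states that for every kernel $f$ there are probability measures $\pi$ on $X$ and $\pi'$ on $Y$ such that, for all $\phi,\phi'$,
$$|\mathbb Ef(x,y)\phi(x)\phi'(y)|\le2\|f\|_\square\|\phi\|_{L^2(\pi)}\|\phi'\|_{L^2(\pi')}.$$
Discard the points whose $\pi$-mass or $\pi'$-mass exceeds $1/\delta_0$ times their original mass. This leaves sets $U\subseteq X$ and $U'\subseteq Y$, each of measure at least $1-\delta_0$, with
$$\|f1_{U\times U'}\|_{\rm op}\le2\|f\|_\square/\delta_0.\tag{6}$$
The bound persists if $U$ and $U'$ are made smaller.

Let $H$ be a graph on $\{1,\dots,v\}$. An *$H$-system of density $p$* consists of finite probability spaces $V_1,\dots,V_v$ and, for each edge $ij$, a constant $d_{ij}\in[0,1]$ and kernels
$$0\le g_{ij}\le\nu_{ij}\le1/p\quad\text{on }V_i\times V_j.$$
Reversing the indices transposes the kernels. Write
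$$D_{ij}=g_{ij}-d_{ij},\qquad \Lambda_H=\mathbb E\prod_{ij\in E(H)}g_{ij}(x_i,x_j).$$

The system is *$(\eta,c)$-regular* if $\|\nu_{ij}-1\|_\square\le\eta$ and $\|D_{ij}\|_\square\le c$ for every edge. It is *$(\eta,c)$-clean* if, for every edge,
$$\|\nu_{ij}-1\|_{\rm op}\le\eta,\qquad\|D_{ij}\|_{\rm op}\le c,\qquad\sum_{k:\ s_k(D_{ij})>\sqrt\eta}s_k(D_{ij})^2\le144.\tag{7}$$
These conditions become weaker as $\eta$ increases.

**Lemma 4.2.** *For $0<\delta\le1/2$ there is $C=C(v,\delta)$ with the following property. Every $(\eta,c)$-regular $H$-system with $\eta\le1$ becomes $(C\eta,Cc)$-clean after conditioning each $V_i$ on a suitable set of measure at least $1-\delta$.*

*Proof.* Let $\delta_0=\delta/(3v)$. For each edge, omitting indices, take $w$ from Lemma 4.1 and apply (6) to $\nu-1$, to $D$ and to $g-w$. In total we discard measure at most $\delta$ from each $V_i$.

Conditioning on the remaining sets increases operator norms and $L^2$ norms by a factor of at most 2. Afterwards,
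$$\|\nu-1\|_{\rm op}\le\frac{4\eta}{\delta_0},\qquad\|D\|_{\rm op}\le\frac{4c}{\delta_0},\qquad\|g-w\|_{\rm op}\le\tau:=\frac{8\sqrt\eta}{\delta_0},\qquad\|w-d\|_2\le6.$$

Weyl's inequality gives $s_k(D)\le s_k(w-d)+\tau$. Hence $s_k(D)\le2s_k(w-d)$ whenever $s_k(D)>2\tau$. The squares of these singular values therefore sum to at most $144$. Take $C=(16/\delta_0)^2$. ∎

## 5. The counting lemma

**Theorem 5.1.** *Let $(H,\kappa)$ be $(C_\ell,\kappa_\ell)$ with $\ell\ge3$, or $(K_r,r-1/2)$ with $r\ge4$. For every $0<\varepsilon<1$ there is $c>0$ such that every $(cp^{\kappa-1},c)$-regular $H$-system of density $p\le1$ satisfies*
$$\Lambda_H\ge\prod_{ij\in E(H)}d_{ij}-\varepsilon.$$

Apply Lemma 4.2 with $\delta=\varepsilon/(2v)$. The kernels $g_{ij}$ are nonnegative, so the original count is at least $1-\varepsilon/2$ times the conditioned count. After renaming $c$ and $\varepsilon$, it suffices to prove the theorem for *$(cp^{\kappa-1},c)$-clean* systems with $c\le1$.

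### 5.1. Cycles

Let $m$ be the largest even integer less than $\ell$, and put
$$b=\frac{\ell-m}2+m-2.$$
Then $b=\ell-5/2$ for odd $\ell$ and $b=\ell-3$ for even $\ell$. So $b\ge1/2$, and the system is $(\eta,c)$-clean with $\eta=cp^{1/b}$.

Fix an edge and omit its indices. Since $\mathbb E\nu\le2$, we have $\|\nu-1\|_2^2\le3/p$. Therefore
$$\|\nu-1\|_{S_m}^m\le3\eta^{m-2}/p.$$
Because $m$ is even, $\|D\|_{S_m}^m=\operatorname{tr}(DD^*)^{m/2}$ is an average of products of entries of $D$. The pointwise bound $|D|\le\nu+1$ thus gives
$$\|D\|_{S_m}^m\le\|\nu+1\|_{S_m}^m\le\big(2+\|\nu-1\|_{S_m}\big)^m=O(1+\eta^{m-2}/p).$$

Split the singular values of $D$ at $\sqrt\eta$ and use (7):
$$\|D\|_{S_\ell}^\ell\le144c^{\ell-2}+\eta^{(\ell-m)/2}\|D\|_{S_m}^m=O\big(c+\sqrt\eta+\eta^b/p\big)=O(\sqrt c).$$

Now $\Lambda_{C_\ell}=\operatorname{tr}(g_{12}g_{23}\cdots g_{\ell1})$. Expand each factor as $d_{ij}+D_{ij}$. The constant kernel $d_{ij}$ has $S_\ell$-norm at most 1, so Hölder's inequality for Schatten norms gives
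$$\Big|\Lambda_{C_\ell}-\prod d_{ij}\Big|\le\Big(1+\max_{ij}\|D_{ij}\|_{S_\ell}\Big)^\ell-1.\tag{8}$$
The right side is $O(c^{1/(2\ell)})$. This proves Theorem 5.1 for cycles. ∎

### 5.2. Cliques

The main step is that $D$ has small $S_3$-norm inside a typical neighbourhood.

**Lemma 5.2.** *Consider an $(\eta,c)$-clean triangle system of density $p$ on spaces $X,Y,Z$, where $\eta=cp^{5/2}$ and $c,p\le1$. Let $\nu$ and $D$ be its kernels on $X\times Y$. Let $\alpha$ and $\alpha'$ be the majorants $\nu_{ij}$ on $Z\times X$ and $Z\times Y$. For $z\in Z$ put*
$$D_z(x,y)=\sqrt{\alpha(z,x)}\,D(x,y)\sqrt{\alpha'(z,y)}.$$
*Then $\mathbb E_z\|D_z\|_{S_3}^3=O(\sqrt c)$.*

*Proof.* Write $\alpha_z=\alpha(z,\cdot)$ and $\alpha'_z=\alpha'(z,\cdot)$. We have $D^2\le(\nu+1)/p$ pointwise. So the functions $u(x)=\mathbb E_yD(x,y)^2$ and $u'(y)=\mathbb E_xD(x,y)^2$ satisfy
$$\|u\|_2,\ \|u'\|_2\le\|\nu+1\|_{\rm op}/p\le3/p.$$

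Split the spectral decomposition of $DD^*$ as $A+B$, where $A$ contains the eigenvalues greater than $\eta$. Both parts are positive semidefinite, and both have diagonal at most $u$. By (7),
$$\operatorname{tr}A\le144,\qquad\|A\|_2^2\le144c^2,\qquad\|B\|_2^2\le\eta\|D\|_2^2\le3\eta/p.$$

For $K\in\{A,B\}$ let $K_z(x,x')=\sqrt{\alpha_z(x)\alpha_z(x')}\,K(x,x')$. Then $D_zD_z^*=A_z+B_z+R_z$, where
$$R_z(x,x')=\sqrt{\alpha_z(x)\alpha_z(x')}\ \mathbb E_y\big[(\alpha'(z,y)-1)D(x,y)D(x',y)\big].$$

*The $S_2$-norm of $R_z$.* Use $\alpha\le1/p$, and apply $\|\alpha'-1\|_{\rm op}\le\eta$ for each fixed pair $x,x'$. This gives
$$\mathbb E_z\|R_z\|_2^2\le\frac{\eta^2}{p^2}\,\mathbb E_{x,x',y}D(x,y)^2D(x',y)^2=\frac{\eta^2}{p^2}\|u'\|_2^2\le9c^2p.$$

*The $S_2$-norms of $A_z$ and $B_z$.* For $K\in\{A,B\}$, the kernel $Q(x,x')=K(x,x')^2$ is positive semidefinite by the Schur product theorem. Also $\operatorname{tr}Q\le\|u\|_2^2\le9/p^2$. Diagonalizing $Q$ and using $\|\alpha-1\|_{\rm op}\le\eta$, we get
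$$\mathbb E_z\langle\alpha_z-1,Q(\alpha_z-1)\rangle\le\eta^2\operatorname{tr}Q.$$
Therefore
$$\mathbb E_z\|K_z\|_2^2=\mathbb E_z\langle\alpha_z,Q\alpha_z\rangle\le2\langle1,Q1\rangle+2\eta^2\operatorname{tr}Q\le2\|K\|_2^2+18\eta^2/p^2.$$
With $F_z=B_z+R_z$, we conclude that
$$\mathbb E_z\|A_z\|_2^2=O(c^2),\qquad\mathbb E_z\|F_z\|_2^2=O(cp).\tag{9}$$

*Trace norms.* First,
$$\mathbb E_z\operatorname{tr}A_z=\mathbb E_{z,x}\alpha(z,x)A(x,x)\le\operatorname{tr}A+\eta\|u\|_2\le147.$$
Next, write $\nu+1=2+(\nu-1)$. Since $\alpha$ and $\alpha'$ have operator norm at most 2 and squared $L^2$ norm at most $2/p$,
$$\mathbb E_z\|D_z\|_2^2\le\frac1p\,\mathbb E_z\langle\alpha_z,(\nu+1)\alpha'_z\rangle\le\frac1p\Big(8+\frac{2\eta}p\Big)\le\frac{10}p.$$
As $F_z=D_zD_z^*-A_z$ is a difference of positive semidefinite operators, it follows that
$$\mathbb E_z\|A_z\|_{S_1}=O(1),\qquad\mathbb E_z\|F_z\|_{S_1}=O(1/p).\tag{10}$$

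*Interpolation.* For any family of operators $L_z$, Cauchy–Schwarz gives
$$\mathbb E_z\|L_z\|_{S_{3/2}}^{3/2}\le\big(\mathbb E_z\|L_z\|_{S_1}\big)^{1/2}\big(\mathbb E_z\|L_z\|_{S_2}^2\big)^{1/2}.$$
By (9) and (10), this is $O(c)$ for $A_z$ and $O(\sqrt c)$ for $F_z$. Since $\|D_z\|_{S_3}^3=\|A_z+F_z\|_{S_{3/2}}^{3/2}$, the lemma follows. ∎

*Proof of Theorem 5.1 for $K_r$.* We use induction on $r\ge4$. The system is $(cp^{r-3/2},c)$-clean, so Lemma 5.2 applies to each of its triangles. We may assume that every $d_{ij}\ge\varepsilon$, since otherwise the conclusion is trivial.

For $z\in V_r$ and $i<r$, let $d_i(z)=\mathbb E_xg_{ri}(z,x)$. By (7), $\mathbb E_z(d_i(z)-d_{ri})^2\le c^2$. Call $z$ *good* if, for all distinct $i,j<r$,
$$|d_i(z)-d_{ri}|\le c^{1/12}\qquad\text{and}\qquad\|(D_{ij})_z\|_{S_3}\le c^{1/12}.$$
By Markov's inequality, the good vertices have measure $1-O(c^{1/4})$.

Fix a good $z$, and reweight each $V_i$, $i<r$, by the probability density $\phi_i=g_{ri}(z,\cdot)/d_i(z)$. For small $c$,
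$$\phi_i\le\frac2\varepsilon\,\nu_{ri}(z,\cdot)\le\frac2{\varepsilon p}.$$
A kernel $f$ on the reweighted spaces has the same nonzero singular values as $\sqrt{\phi_i(x)}\,f(x,y)\sqrt{\phi_j(y)}$ on the original spaces. So in the reweighted $K_{r-1}$-system,
$$\|D_{ij}\|_{S_3}\le\frac2\varepsilon\,c^{1/12},\qquad\|\nu_{ij}-1\|_{\rm op}\le\frac2\varepsilon\,cp^{r-5/2}.$$

Let $\Lambda^z$ be the $K_{r-1}$-count of this system. Then $\Lambda^z\ge\prod_{i<j<r}d_{ij}-o(1)$ as $c\to0$, uniformly in $p$ and $z$. For $r=4$ this follows from (8), which holds in every system. For $r>4$ it follows from the induction hypothesis, because both displayed norms dominate the cut norm. Finally,
$$\Lambda_{K_r}\ge\mathbb E_z\Big[1_{\{z\text{ good}\}}\,\Lambda^z\prod_{i<r}d_i(z)\Big]\ge\prod_{i<j\le r}d_{ij}-o(1).\qquad∎$$

## 6. Removal and stability

We now deduce Theorem 1.3 and sufficiency in Theorem 1.2 by the standard regularity argument. Call a pair of disjoint sets $(U,W)$ *$(\xi,p)$-regular* if, for all $X\subseteq U$ and $Y\subseteq W$ with $|X|\ge\xi|U|$ and $|Y|\ge\xi|W|$, the densities of $(X,Y)$ and $(U,W)$ differ by at most $\xi p$.

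**Sparse regularity lemma** (Kohayakawa and Rödl; see [K]). *For every $\xi>0$ there are $M$ and $\zeta>0$ such that the following holds. Let $G$ be a sufficiently large graph with $e(X,Y)\le2p|X||Y|$ for all disjoint $X,Y$ of size at least $\zeta v(G)$. Then $V(G)$ splits into an exceptional set of size at most $\xi v(G)$ and $K$ classes of equal size, with $1/\xi\le K\le M$, such that all but at most $\xi K^2$ pairs of classes are $(\xi,p)$-regular.*

Let $(H,\kappa)$ be as in Theorem 5.1, and let $G$ be as in one of the three properties. Given $\varepsilon$, choose $\theta$ small, then $\xi$ much smaller, then $M$ and $\zeta$, and finally $c$ and $\delta$ small.

We may assume that $n$ is large. For bounded $n$ the removal statements are trivial when $\delta$ is small. In the nonpartite setting, taking $X=Y$ to be a single vertex also shows that $n\ge1/c$.

Jumbledness gives
$$e_G(X,Y)\le p|X||Y|+O(cpn^2)\quad\text{for all }X,Y.\tag{11}$$
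So the regularity lemma applies. Let $m$ be the class size. By (11), every pair of classes has density at most $(1+\xi)p$.

Let $R$ be the graph on the classes whose edges are the regular pairs of density at least $\theta p$. Delete from $G$ every edge that does not lie in a pair of $R$. In the partite setting, call the intersection of a class with some $V_i$ a *cell*, and also delete the edges that meet cells of size less than $\theta m$. By (11), only $O(\theta pn^2)$ edges are deleted. Call the remaining graph $G_0$.

**Claim.** *Let $X_1,\dots,X_v$ be disjoint sets of size at least $\theta m$, each inside a class. Suppose that the classes of $X_i$ and $X_j$ are adjacent in $R$ whenever $ij\in E(H)$. In the partite setting, suppose also that $X_i\subseteq V_i$. Then $G$ has more than $\delta p^{e(H)}n^v$ copies of $H$, which are transversal in the partite setting.*

*Proof.* Give each $X_i$ the uniform measure. On $X_i\times X_j$, let $g_{ij}$ and $\nu_{ij}$ be the indicators of $G$ and of the host graph, divided by $p$. Let $d_{ij}$ be the density of the corresponding pair of classes divided by $p$, capped at 1. Then $d_{ij}\ge\theta$.

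For $X\subseteq X_i$ and $Y\subseteq X_j$ we have
$$\big|e_G(X,Y)/p-d_{ij}|X||Y|\big|\le2\xi m^2.$$
This follows from regularity when $|X|,|Y|\ge\xi m$, and from (11) otherwise. Hence $\|D_{ij}\|_\square\le8\xi/\theta^2$. Jumbledness gives $\|\nu_{ij}-1\|_\square=O(cM/\theta)\,p^{\kappa-1}$.

By our choice of constants, Theorem 5.1 yields $\Lambda_H\ge\theta^{e(H)}/2$. So there are at least $\frac12(\theta p)^{e(H)}(\theta m)^v$ labelled copies of $H$. Since $m\ge n/(2M)$, the claim holds for small $\delta$. ∎

**Removal.** Suppose that $G_0$ contains a copy of $H$, transversal in the partite setting. Then there are sets $X_i$ as in the Claim. In the partite setting, take the cells containing the vertices of the copy. Otherwise, take disjoint subsets of size $\lfloor m/v\rfloor$ of their classes. The Claim now contradicts the hypothesis on $G$. So passing to $G_0$ destroys all the copies, at a cost of at most $\varepsilon pn^2$ edges.

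**Stability.** Let $H$ have chromatic number $k+1$. If $G$ is $H$-free, the Claim shows that $R$ is $H$-free. From $e(G_0)\le(1+\xi)pm^2e(R)$ we get
$$e(R)\ge\big(1-1/k-O(\theta)\big)K^2/2.$$
The Erdős–Simonovits stability theorem [Si] states that an $H$-free graph on $K$ vertices with $(1-1/k-o(1))K^2/2$ edges can be made $k$-partite by deleting $o(K^2)$ edges. So $R$ becomes $k$-partite after deleting at most $\varepsilon K^2/4$ edges. These correspond to at most $\varepsilon pn^2/2$ edges of $G_0$. Hence $G$ becomes $k$-partite after at most $\varepsilon pn^2$ deletions.

A property that holds at one exponent holds at all larger ones. Together with Section 2.2, this completes the proofs of Theorems 1.2 and 1.3. ∎

We do not know whether $r-1/2$ is sharp for $r\ge4$. The recent $K_4$-free graphs of Han, Ihringer and Van Maldeghem [HIVM] are $(p,O(p^3n))$-jumbled, and hence far from tripartite. The critical exponent for $K_4$-stability therefore lies between $3$ and $7/2$.

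## References

[A] N. Alon, Explicit Ramsey graphs and orthonormal labelings, *Electron. J. Combin.* 1 (1994), R12.

[ABSS] P. Allen, J. Böttcher, J. Skokan, M. Stein, Regularity inheritance in pseudorandom graphs, arXiv:1606.01168.

[ACHKRS] N. Alon, A. Coja-Oghlan, H. Hàn, M. Kang, V. Rödl, M. Schacht, Quasi-randomness and algorithmic regularity for graphs with general degree distributions, *SIAM J. Comput.* 39 (2010).

[AK] N. Alon, N. Kahale, Approximating the independence number via the $\vartheta$-function, *Math. Programming* 80 (1998).

[BCCZ] C. Borgs, J. T. Chayes, H. Cohn, Y. Zhao, An $L^p$ theory of sparse graph convergence I: limits, sparse random graph models, and power law distributions, arXiv:1401.2906.

[Be] F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, *Proc. Nat. Acad. Sci. USA* 32 (1946), 331–332.

[BLS] S. Berger, J. Lee, M. Schacht, Odd cycles in subgraphs of sparse pseudorandom graphs, arXiv:1906.05100.

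[C] D. Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525.

[CFSZ] D. Conlon, J. Fox, B. Sudakov, Y. Zhao, The regularity method for graphs with few 4-cycles, arXiv:2004.10180.

[CFZ] D. Conlon, J. Fox, Y. Zhao, Extremal results in sparse pseudorandom graphs, *Adv. Math.* 256 (2014), 206–290.

[Go] W. T. Gowers, Decompositions, approximate structure, transference, and the Hahn–Banach theorem, *Bull. London Math. Soc.* 42 (2010).

[HIVM] J. Han, F. Ihringer, H. Van Maldeghem, Optimally pseudorandom $K_4$-free graphs, arXiv:2609.32461.

[HR] H. A. Helfgott, A. de Roton, Improving Roth's theorem in the primes, *Int. Math. Res. Not.* (2011).

[K] Y. Kohayakawa, Szemerédi's regularity lemma for sparse graphs, in *Foundations of Computational Mathematics*, Springer, 1997.

[Ko] S. Kopparty, Cayley graphs, lecture notes, Rutgers University, 2011.

[KRSS] Y. Kohayakawa, V. Rödl, M. Schacht, J. Skokan, On the triangle removal lemma for subgraphs of sparse pseudorandom graphs, in *An Irregular Mind: Szemerédi is 70*, Springer, 2010, 359–404.

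[Pa] A. Pascadi, The sparse regularity method with Schatten norms and entropy, arXiv:2305.08567.

[Pi] G. Pisier, Grothendieck's theorem, past and present, *Bull. Amer. Math. Soc.* 49 (2012).

[RTTV] O. Reingold, L. Trevisan, M. Tulsiani, S. Vadhan, Dense subsets of pseudorandom sets, *FOCS* 2008.

[Si] M. Simonovits, A method for solving extremal problems in graph theory, stability problems, in *Theory of Graphs (Tihany, 1966)*, Academic Press, 1968.

[SSV] B. Sudakov, T. Szabó, V. H. Vu, A generalization of Turán's theorem, *J. Graph Theory* 49 (2005).
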